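\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=26mm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cI}{\mathcal I}
\newcommand{\cT}{\mathcal T}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\LE}{LE}

\begin{document}
\title{The interchange process on the square lattice has no infinite cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that at every time $\beta>0$ the interchange process on $\Z^2$ almost surely has only finite cycles. This is the two-dimensional part of T\'oth's conjecture. In particular the critical parameter for infinite loops on $\Z^2$ is infinite, while the coupled bond percolation has an infinite cluster for all $\beta>\ln2$. We show that infinite cycles would have a diffusivity $D_j$ on the $j$-th scale with $\sum_j1/D_j<\infty$, and also that $D_j=O(j\log j)$. The main new tool is a concentration inequality for arbitrary networks of independent switches.
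\end{abstract}
\maketitle

\section{Introduction}
Attach a time circle of length $\beta$ to each vertex of a graph, and put a rate one Poisson process of \emph{crosses} on each edge. A particle runs around the circle of its current vertex and jumps whenever it meets a cross. Its position after one full turn defines a random permutation $\pi$ of the vertices. This is the interchange, or random stirring, process of Harris \cite{Har72}. It is the case $u=1$, $\theta=1$ of the random loop model \cite{Uel13}. T\'oth \cite{Tot93} showed that the same model with a weight $\theta=2$ for each cycle represents the quantum Heisenberg ferromagnet.

The basic question is whether $\pi$ has infinite cycles. Each cycle lies in one cluster of the edges that carry a cross, so all cycles are finite when this percolation is subcritical. M\"uhlbacher \cite{Muh21} proved that on graphs of bounded degree they stay finite a little beyond the percolation threshold; see \cite{BKK24,KLM26} for later work on this comparison. He names lattices of small dimension as the eventual goal and records the question as open on $\Z^d$, $d\ge2$. T\'oth's conjecture, as stated in \cite{ES22}, predicts infinite cycles at large $\beta$ when $d\ge3$, and only finite cycles at every $\beta$ when $d=2$. Long cycles were found on trees \cite{Ang03,Ham15} and on the complete graph \cite{Sch05}, and Elboim and Sly \cite{ES22} obtained infinite cycles at large $\beta$ for $d\ge5$.

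For $d=2$ we know of no earlier proof of finiteness beyond the range reached by comparison with percolation. The Mermin--Wagner theorem \cite{MW66} excludes macroscopic loops for the weights $\theta=2,3,\dots$ \cite{Uel13}, and Taggi and Wu \cite{TW24} proved a theorem of this type for dimers and related lattice permutations. Those proofs go through a spin system with a continuous symmetry. At $\theta=1$ the spin system of \cite{Uel13} is trivial and says nothing about the loops. In this paper we prove the conjecture for $d=2$ and all $\beta$ by working with the loops directly.

Section \ref{sec:setting} states the result and Section \ref{sec:proof} proves it. Section \ref{sec:gen} says which parts of the proof extend and what remains open.

\section{Setting and Result}\label{sec:setting}
Let $\P=\P_\beta$ be the law of the crosses on $\Z^2$, and let $\mathcal C(x)$ be the cycle of $\pi$ containing $x$. As in \cite{Muh21}, put $\beta_c=\inf\{\beta:\P_\beta(|\mathcal C(0)|=\infty)>0\}$ and $\beta_c^{\rm per}=-\ln(1-p_c)$, where $p_c$ is the threshold of bond percolation. On $\Z^2$ we have $\beta_c^{\rm per}=\ln2$.

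\begin{thm}\label{thm:main}
For every $\beta>0$, almost surely all cycles of the interchange process on $\Z^2$ are finite. That is, $\beta_c=\infty$.
\end{thm}

A finite cycle is determined by the crosses in a finite box, so the theorem passes to large tori.

\begin{cor}
Fix $\beta>0$ and let $a_n\to\infty$. On $(\Z/n\Z)^2$, the expected fraction of vertices in cycles longer than $a_n$ tends to zero. In particular there are no macroscopic cycles.
\end{cor}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{Intuition}
Suppose that infinite cycles exist. We will see that they then resemble planar Brownian motion, with a diffusivity $D_j$ that may depend on the scale $j$. A cycle closes on scale $j$ with probability at least of order $1/D_j$, so $\sum1/D_j<\infty$. We have to show that $D_j$ cannot grow this fast.

The diffusivity changes only through the correlation between the past and the future of a trajectory. Take a small box around the origin, and suppose that $k$ long strands run through it. In the plane strands must cross, and we use this to show that a surrounding annulus of $O(\log D_j)$ scales shuffles them almost uniformly. The past and the future of the origin can then be replaced by averages over $k$ strands. Our concentration inequality bounds the relative variance of these averages by $O(1/k)$. A series law for annuli gives $k\ge cD_j/\log D_j$. Thus $D_j$ grows by $O(\log D_j)$ per scale, which is too slow. Following a conductance from scale to scale in this way is the point of view of the scaling theory of localisation \cite{AALR79}.

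\subsection{Preliminary reductions}
Fix $\beta$. Let $\cI$ be the set of sites on infinite cycles, and assume for contradiction that $m=\P(0\in\cI)>0$. Write $\P^\infty=\P(\,\cdot\mid0\in\cI)$. The law $\P$ is invariant under lattice symmetries and under time reversal. Since $\pi$ is a translation-covariant bijection, moving the origin to $\pi(0)$ preserves $\P$ and $\P^\infty$. We put $\Lambda_r(y)=\{x:|x-y|_\infty\le r\}$ and $\Lambda_r=\Lambda_r(0)$. Constants $c,C>0$ may depend on $\beta$.

\emph{Gates and arcs.} We generate the crosses from rate two Poisson processes of \emph{gates}. Each gate is independently \emph{on} (a cross) or \emph{off} with probability $1/2$. Cut the circle of each site at time $0$ and at the gates touching it, and call the intervals \emph{wires}. A gate matches two incoming wires with two outgoing wires, and \emph{flipping} its state changes the matching.

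An \emph{arc} is a finite sequence of distinct consecutive wires of a trajectory. It is determined by its \emph{ends}, the first and the last wire. It \emph{visits} the sites of its wires and \emph{passes} the gates between them. It starts at, ends at or \emph{contains} a site $x$ if this is true of the point $(x,0)$. Two arcs are \emph{disjoint} if they share no wire. They may still share sites and gates. Altogether, disjoint arcs pass a given gate at most twice.

\emph{Pins and segments.} Give the sites independent uniform labels in $[0,1]$. For $h\le1/2$, an \emph{$h$-pin} is a site with label less than $h$. The \emph{$h$-segment from $x$} is the arc from $x$ to the first of $\pi(x),\pi^2(x),\dots$ that is an $h$-pin or equals $x$. Let $\xi_h(x)$ be its displacement, and let $\varrho_h(x)$ be the least $r$ such that it stays in $\Lambda_r(x)$. We omit $x$ when $x=0$. Define
\[
\sigma(h)^2=\E|\xi_h|^2,\qquad D(h)=h\,\sigma(h)^2,\qquad h_j=4^{-j},\qquad \ell_j=\sigma(h_j),\qquad D_j=D(h_j).
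\]

\begin{pro}\label{pro:main}
If $m>0$, then
\begin{enumerate}
\item[(a)] $\sum_j1/D_j<\infty$;
\item[(b)] $D_{j+1}\le D_j+C\log D_j$ for all large $j$.
\end{enumerate}
\end{pro}

Part (b) gives $D_j\le Cj\log j$, which contradicts (a). So the proposition implies Theorem \ref{thm:main}. We need two more notions for its proof.

\emph{Pieces.} Given a finite $\Omega\subset\Z^2$ and a set of pins, cut the trajectories at the pins and at the crosses on the boundary edges of $\Omega$. The resulting arcs in $\Omega$ are its \emph{pieces}; closed loops that were not cut are discarded. No pins are used unless we mention them. A piece of an annulus is an \emph{out-arc} if it goes from the inner to the outer boundary, and an \emph{in-arc} if it goes the other way. Each boundary cross begins one piece and ends one, so there are as many in-arcs as out-arcs. Let $k(r,r')$ be the expected number of out-arcs of $\Lambda_{r'}\setminus\Lambda_r$. It does not increase when the annulus is enlarged.

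\emph{Inserting a transposition.} Fix a lattice path from $x$ to $y$. Add crosses along it and back again, using the last edge only once, at ordered uniform times between $0$ and the first gate touching the path. This replaces $\pi$ by $\pi\circ(x\,y)$ and alters trajectories only on the path. The law of the new configuration is absolutely continuous with respect to $\P$.

\subsection{A concentration inequality}
A \emph{network} is a finite directed graph made of sources (one outgoing edge), sinks (one incoming edge) and switches (two of each). Directed cycles are allowed. Each switch independently, and with an arbitrary bias, picks one of the two matchings of its incoming with its outgoing edges. Following the paths from the sources gives a random bijection $\Pi$ from sources to sinks.

The next lemma resembles Finner's inequality \cite{Fin92} and the inequality of Carlen, Lieb and Loss for uniform permutations \cite{CLL06}. The difference is that a path chooses adaptively which switches it reads.

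\begin{lem}\label{lem:network}
\textup{(i)} Partition the sources into $A_1,\dots,A_n$, $n\ge2$, and let $f_i$ be a function of the set $\Pi(A_i)$. Then
\[
\Var\Big(\sum_if_i\Big)\le\Big(3-\frac1{n-1}\Big)\sum_i\Var f_i .
\]
\textup{(ii)} Let $N=\sum_af_a$, where $f_a\in\{0,1\}$ is a function of $\Pi(a)$. Then $\P(N<\E N/2)\le e^{-\E N/20}$.
\end{lem}

\begin{proof}
(i) Let $\cT_i$ be generated by the paths from $A_i$. We claim that every function $G$ of $\Pi(A_1),\dots,\Pi(A_n)$ satisfies
\begin{equation}\label{eq:dual}
\sum_i\Var\E[G\mid\cT_i]\le\Big(3-\frac1{n-1}\Big)\Var G .
\end{equation}
For $G=\sum f_i$ we have $\Var G=\sum_i\Cov(\E[G\mid\cT_i],f_i)$, so (i) then follows by Cauchy--Schwarz.

We use induction on the number of switches. If no source is joined to a switch, $G$ is constant. Otherwise let $v$ be a switch joined to a source, say in $A_1$. Let $s\in\{0,1\}$ be its state and $\partial G=G|_{s=1}-G|_{s=0}$. The event $V_i$ that a path from $A_i$ reaches $v$ does not depend on $s$. Put $b=\E\,\partial G$ and $b_i=\E[\partial G;V_i]$. The event $V_1$ always occurs, and at most one other $V_i$ does. If no other does, flipping $v$ changes none of $\Pi(A_2),\dots,\Pi(A_n)$. It then does not change $\Pi(A_1)$ either, and $\partial G=0$. Hence
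\[
b_1=b,\qquad\sum_{i\ge2}b_i=b .
\]
On $V_i$ the state $s$ is known from $\cT_i$, and on $V_i^c$ it is independent of $\cT_i$. So
\[
\E[G\mid\cT_i,s]=\E[G\mid\cT_i]+\mathbf 1_{V_i^c}(s-\E s)\,\E[\partial G\mid\cT_i].
\]
The two terms are orthogonal, and the second has mean square at least $\Var(s)(b-b_i)^2$. Therefore
\[
\Var\E[G\mid\cT_i]\le\E\Var\big(\E[G\mid\cT_i,s]\bigm|s\big)+\Var(s)\big(b^2-(b-b_i)^2\big).
\]
The last brackets sum to $3b^2-\sum_{i\ge2}b_i^2\le(3-\frac1{n-1})b^2$. Given $s$, we have a network with one switch fewer. The induction hypothesis and the identity $\Var G=\E\Var(G\mid s)+\Var(s)b^2$ give \eqref{eq:dual}.

(ii) Now let the groups be single sources, and let $H$ denote relative entropy with respect to the law of the network in question. We claim that $\sum_aH(\mu|_{\cT_a})\le3H(\mu)$ whenever the density of $\mu$ is a function of $\Pi$. We use the same induction. Let $\rho(s)$ be the density of the $\mu$-law of $s$, let $H_0=\E[\rho\log\rho]$, and let $\mu^s=\mu(\,\cdot\mid s)$. Then $H(\mu)=H_0+\E_\mu H(\mu^s)$. Apply the chain rule to $(\cT_a,s)$ in both orders. Any law $\nu$ for $s$ has relative entropy at least $\E_\nu\log\rho$, and using this on $V_a^c$ gives
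\[
H(\mu|_{\cT_a})\le\E_\mu H(\mu^s|_{\cT_a})+\E_\mu[\mathbf 1_{V_a}\log\rho].
\]
Let $\alpha$ be the $\mu$-probability that only one $V_a$ occurs. On this event the density of $\mu$ does not depend on $s$. So $\alpha\le\min(1,\rho)$, and the last terms above sum to
\[
2H_0-\alpha\,\E\log\rho=2H_0+\alpha\,\E[\rho-1-\log\rho]\le3H_0 .
\]
Here we used $\min(1,t)(t-1-\log t)\le t\log t-t+1$. This proves the claim.

Take $\mu=\P(\,\cdot\mid N<\E N/2)$. The variational formula for entropy, tested with $-f_a\log2$, gives $H(\mu|_{\cT_a})\ge\frac12\E f_a-\log2\cdot\E_\mu f_a$. Summing over $a$, we get $-3\log\P(N<\E N/2)\ge\frac12(1-\log2)\E N$.
\end{proof}

\begin{cor}\label{cor:conc}
Let $\Omega$ be finite, and let its sites be pins independently, with arbitrary probabilities. Let $f$ be a function of the two pins or boundary edges at which a piece begins and ends, with $f=0$ when these coincide. Let $N=\sum f$ be the sum over all pieces. Then $\Var N\le3\,\E\sum f^2$. If $f\in\{0,1\}$, then also $\P(N<\E N/2)\le e^{-\E N/20}$.
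\end{cor}

\begin{proof}
Sweep $n$ times through the edges touching $\Omega$. At each step place a switch that acts as a cross with probability $\beta/n$, and close up time periodically. For a boundary edge, join the outer side of the switch to a source and a sink of its own. Represent each possible pin by such a switch too. Apply Lemma \ref{lem:network} and let $n\to\infty$. The ordered list of crosses converges in total variation, and the number of pieces has bounded moments.
\end{proof}

The same limit shows that Lemma \ref{lem:network}(i) applies to groups of pieces.

\subsection{Rewiring two arcs}
The \emph{loop erasure} $\LE(a)$ of an arc $a$ is obtained as follows. Walk along $a$. At a gate that $a$ passes again later, continue with the wire that follows the second passage. The omitted wires form an \emph{erased loop}, and the gate is its \emph{root}. Flipping the root detaches the erased loop from $a$ and closes it. The sites of $\LE(a)$ form a lattice path between the ends of $a$. Once $\LE(a)$ has left a gate, the rest of $a$ never passes that gate.

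An ordered pair $(a,b)$ of disjoint arcs is \emph{in contact} if $b$ passes a gate of $\LE(a)$. The \emph{swap} flips the first such gate $v$ along $\LE(a)$, which exchanges the parts of $a$ and $b$ after $v$. This is Fomin's involution \cite{Fom01}.

\begin{lem}\label{lem:swap}
After the swap the two arcs are again in contact, with the same gate $v$. So the swap is a measure-preserving involution on configurations with a marked pair in contact.
\end{lem}

\begin{proof}
The gates of $\LE(a)$ before $v$ are passed neither by $b$ nor by the part of $a$ after $v$. Hence the new first arc has the same loop erasure up to $v$. The new second arc passes $v$ and no earlier gate of it. Given the positions of the gates, their states are uniform.
\end{proof}

Two arcs can cross in the plane at different times and have no gate in common. The next lemma turns such a crossing into a contact at bounded cost. Distances of order one are graph distances.

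\begin{lem}\label{lem:surgery}
Fix $d\in\{0,3\}$. Let $a,b$ be disjoint arcs of a configuration $\omega$. Suppose that $\LE(a)$ and $b$ both come within distance $d$ of a site $z$, and that the four ends are at distance more than $d+3$ from $z$. Let $U$ be the set of sites within distance $d+2$ of $z$. There is a randomised operation $(\omega,a,b)\mapsto(\omega',a',b')$ with the following properties.
\begin{enumerate}
\item[(i)] The pair $(a',b')$ is in contact and has the same ends as $(a,b)$. Outside $U$ the new arcs lie in $a\cup b$. They contain no additional pins.
\item[(ii)] Only gates touching $U$ and gates passed twice by $a$ are changed. No pins are added, and only pins in $U$ are removed.
\item[(iii)] Let $\mathcal A(\omega)$ be a family of such pairs, each with a choice of $z$, and let $\mathcal B(\omega)$ be any family of pairs. If the operation always takes pairs of $\mathcal A(\omega)$ to pairs of $\mathcal B(\omega')$, then $\E|\mathcal A|\le C\,\E|\mathcal B|$, where $C$ depends only on $\beta$.
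\end{enumerate}
\end{lem}

\begin{proof}
If $(a,b)$ is in contact, we do nothing. Assume that it is not, and let $\lambda=\LE(a)$.

\emph{Step 1: detaching.} Flip the root of each erased loop of $a$ that passes, or is rooted at, a gate touching $U$. The shortened arc $a_1$ has loop erasure $\lambda$, and it passes gates touching $U$ only along $\lambda$. If $N$ gates touch $U$, at most $2N$ closed loops pass them. Each detached loop was rooted at the first gate of $\lambda$ that it passes. So this step is at most $4^N$-to-one.

\emph{Step 2: clearing.} The \emph{entries} are the crosses by which $a_1$ and $b$ first enter $U$. The \emph{exits} are those by which they leave $U$ for the last time. Keep these and delete all other gates touching $U$. The four crosses are distinct, except that the entry and the exit of $b$ may coincide. We count such a cross as an exit followed immediately by an entry.

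Choose a time interval $I$ of length $\beta/4$ with no entry or exit in its interior, and order times starting from the end of $I$. A \emph{gap} is the interval between two consecutive entries or exits at the same site of $U$. It is \emph{tight} if it begins with an entry or ends with an exit. Every tight gap contained a deleted gate at its site. Otherwise $\lambda$ or $b$ would run along the gap and pass both bounding crosses. As there is no contact, these would be its own entry and exit, and it would not come within distance $d$ of $z$.

\emph{Step 3: rebuilding.} The sites of $U$ with an entry or exit are at distance $d+2$ from $z$, so no two are adjacent. At most two of them have gaps. Give these distinct neighbours at distance $d+1$ from $z$, called their \emph{helpers}. We put one new gate in each tight gap, on the edge to the helper. We also put a bounded number of new gates inside $U$ during $I$, where they can realise any permutation of $U$. The aim is to join the entries to the exits by two strands in $U$ that share a gate.

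Suppose first that no gap goes from an entry to an exit. Then at each site the exits precede the entries. Turn all gates in gaps on. Both entering strands now stay in $U$ until $I$, and both exiting strands come from $I$. Join them during $I$, and let them share a gate there.

Suppose next that a gap $J$, at a site $x$ with helper $y$, goes from an entry to an exit. Leave the gate in $J$ off and turn the gates in the other tight gaps on. One strand runs straight along $J$. A cross on $xy$ before $J$ takes the other entering strand to $y$, and a cross on $xy$ after $J$ takes the other exiting strand from $y$. If both crosses are present, these two are already joined. If not, the first reaches $I$ and the second comes from $I$. We join them there, by way of one full turn around the circle of $y$ if neither cross is present. In every case the second strand is at $y$ during $J$, so it passes the gate in $J$.

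By flipping the shared gate if necessary, we join each arc to its own exit. If the shared gate now lies on an erased loop of the first arc, the root of that loop is a new gate. In that case flip both the root and the shared gate. This moves the loop to the second arc, which then passes the root. We obtain a pair $(a',b')$ in contact. The old gates of $\LE(a')$ belong to $\lambda$, so all contacts occur at new gates. Finally, resample the labels in $U$ uniformly from $[1/2,1]$. This proves (i) and (ii).

\emph{Step 4: the cost.} Since all contacts lie in $U$, the output determines $z$ up to boundedly many choices. Given $z$, it determines the entries and exits. Fix $z$ and the four ends. In the configuration obtained after Step 1, fix also the entries, the exits and the gates not touching $U$. By the Mecke formula, the other gates touching $U$ form a Poisson process. The total mass of the inputs leading to these data is at most
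\[
\E\big[4^N;\ \text{each tight gap contains a gate at its site}\big]\le C\prod_{J\text{ tight}}|J| .
\]
Choose the times of the new gates uniformly, subject to their prescribed order. The output then has density at most $C/\prod|J|$ with respect to the Poisson process and the labels. Multiplying the two bounds gives (iii).
\end{proof}

We call this operation followed by the swap \emph{rewiring}; it is used with $d=0$. It gives an arc from the beginning of $a$ to the end of $b$, and an arc from the beginning of $b$ to the end of $a$. By Lemma \ref{lem:swap}, property (iii) holds for rewiring too. A third arc is unaffected if it is disjoint from $a$ and $b$ and stays at distance more than $3$ from $z$.

\subsection{Asymptotic independence}
Let $\nu_r$ be the number of infinite cycles containing a site of $\Lambda_r$. Make all sites of $\Lambda_r$ pins. Then $\nu_r$ is the limit, as $\Omega\uparrow\Z^2$, of the number of pieces from these pins to the boundary of $\Omega$. Hence $\Var\nu_r\le3\E\nu_r$.

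The next proof rests on the fact that three groups of paths cannot all determine the same fair bit. Gladkov and Zimin \cite{GZ24} found a related obstruction for three terminals in bond percolation.

\begin{lem}\label{lem:many}
$\E\nu_r\to\infty$ as $r\to\infty$.
\end{lem}

\begin{proof}
By ergodicity the number of infinite cycles is an almost sure constant, and it is positive. Suppose that it is finite. Fix $\e>0$. Choose $r$ so that $X=\Lambda_r$ contains a site of every infinite cycle with probability at least $1-\e$. Let $Y$ be a distant horizontal translate of $X$, and cut the trajectories at all sites of $X\cup Y$.

Suppose that one of the resulting arcs goes from $X$ to $Y$ and another from $Y$ to $X$. Inserting a suitable transposition in each box then creates a finite cycle meeting both. The probability of such a cycle tends to zero as the boxes separate. There are boundedly many choices of transpositions, and the densities of the modified laws are uniformly integrable. So the probability that both arcs exist also tends to zero.

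Thus, with probability at least $1-3\e$, one of two cases holds. In the first, no arc goes from $Y$ to $X$, and all infinite cycles run through $X$ and then through $Y$. The second is its mirror image and is equally likely. In a large box $\Omega$ consider the indicators of three events: some piece goes from $\partial\Omega$ to $X$; some piece goes from $X$ to $Y$; some piece goes from $Y$ to $\partial\Omega$. Up to an error that vanishes as $\Omega\uparrow\Z^2$, all three equal $1$ in the first case and $0$ in the second. Their sum has variance $9/4-O(\e)$. But Lemma \ref{lem:network}(i) with $n=3$ bounds this variance by $\frac52\cdot\frac34<\frac94$.
\end{proof}

Under $\P^\infty$, count the origin as a pin. Let $Z_1,Z_2,\dots$ be the values of $(\xi_h,\varrho_h)$ for the successive $h$-segments from the origin. This sequence is stationary. A \emph{test function} is a smooth bounded function $\phi(\xi,\varrho)$ with bounded gradient that does not depend on $\varrho$ for large $\varrho$.

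\begin{lem}\label{lem:indep}
Let $h\to0$ and $L\to\infty$ in any way. For fixed test functions,
\[
\E^\infty\prod_{i=1}^n\phi_i(Z_i/L)-\prod_{i=1}^n\E^\infty\phi_i(Z_1/L)\to0 .
\]
\end{lem}

\begin{proof}
We first show that the shift of the gates along $\pi$ is ergodic under $\P^\infty$. The argument is in the spirit of \cite{LS99}. The forward and backward averages of a bounded local function along an infinite cycle almost surely exist and agree. If $x$ and $y$ are on different infinite cycles, inserting $(x\,y)$ creates a cycle with the backward average of one and the forward average of the other. By absolute continuity, all infinite cycles have the same average. It is translation invariant, hence deterministic.

For $x\in\cI$, count $x$ as a pin. Let $F(x)$ be the value of $\phi_n$ on the rescaled segment from $x$. Let $G(x)$ be the product of $\phi_1,\dots,\phi_{n-1}$ over the $n-1$ preceding segments. Put $f=\E^\infty F(0)$, $g=\E^\infty G(0)$ and $\chi=\E^\infty G(0)F(0)$. By induction it suffices to show that $\chi-gf\to0$.

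Moving $x$ one step along its cycle changes $F$ and $G$ by $o(1)$ in probability. By the ergodic theorem, each of $F(0)$, $G(0)$ and $G(0)F(0)$ is therefore asymptotically uncorrelated, under $\P^\infty$, with any fixed integrable function of the gates. It follows that for a fixed site $x$ and a fixed event $E\subset\{0,x\in\cI\}$ determined by the gates,
\begin{equation}\label{eq:renyi}
\E[G(0)F(x);E]=\chi\,\P(E)+o(1).
\end{equation}
Indeed, where $0$ and $x$ are on the same cycle we may replace $F(x)$ by $F(0)$. Elsewhere we insert $(0\,x)$. This turns $G(0)F(x)$ into $G(0)F(0)+o(1)$, and the restriction of $\P$ to this part of $E$ into a measure with a fixed integrable density.

Let $\mathcal E$ be the set of last sites of the infinite cycles in $\Lambda_r$, so $|\mathcal E|=\nu_r$. Let $S=\sum_{x\in\mathcal E}F(x)$. For fixed $r$, the previous paragraph gives
\begin{equation}\label{eq:meanS}
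\E S=f\,\E\nu_r+o(1).
\end{equation}
Write $\phi_n(\xi,\varrho)=\phi_n(\xi,\infty)-\int\mathbf 1_{\varrho\le s}\,\partial_\varrho\phi_n(\xi,s)\,ds$, and add the sites of $\Lambda_r$ to the pins. Up to $o(1)$ in $L^2$, the term of $S$ with parameter $s$ is a sum over the pieces of $\Lambda_{sL}$ from $\Lambda_r$ to a pin outside $\Lambda_r$. With probability $1-o(1)$ there are at most $\nu_r$ such pieces, and there are never more than $|\Lambda_r|$. The first term is the limiting case $s=\infty$. Corollary \ref{cor:conc} and Minkowski's inequality give $\Var S\le C\E\nu_r+o(1)$. Hence $\|S-f\nu_r\|_2\le C\sqrt{\E\nu_r}+o(1)$. By \eqref{eq:renyi},
\[
(\chi-gf)\,\E[\nu_r;0\in\cI]=\E[G(0)(S-f\nu_r);0\in\cI]+o(1).
\]
Since $\E[\nu_r;0\in\cI]\ge m\E\nu_r-\sqrt{3\E\nu_r}$, we conclude by letting $r\to\infty$ and using Lemma \ref{lem:many}.
\end{proof}

Under $\P^\infty$, an $h/K$-segment consists of a geometric number of $h$-segments. This number has mean $K$ and is independent of the segments. We use this fact repeatedly.

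\subsection{A first good scale}
Call a pair $(h,L)$ \emph{$\gamma$-good} if
\[
\P^\infty\big(|\xi_{2h}|\ge\gamma L,\ \varrho_{2h}\le L\big)\ge\gamma .
\]
To find good pairs, we must rule out that segments make long excursions and then end close to where they began.

Let $g(\ell)=k(\ell,2\ell)$. Then $g(\ell)\ge\E\nu_\ell\to\infty$. Covering $\Lambda_{2\ell}$ by four translates of $\Lambda_\ell$ shows that $g(2\ell)\le4g(\ell)$. Call $\ell=2^j$ \emph{regular} if $g(2^{-i}\ell)\le4^{11i}g(\ell)$ for $0\le i\le j$. The total decrease of $\log_4g(2^j)$ over $j\le J$ is at most $J+C$. Starting from the top, cover the irregular $j\le J$ by disjoint intervals on which it decreases at average rate more than $11$. This shows that the irregular $j$ have upper density at most $1/11$.

For regular $\ell$ and any $\eta>0$,
\begin{equation}\label{eq:macro}
\big\|\text{maximal number of disjoint arcs of diameter $\ge\eta\ell$ in }\Lambda_{10\ell}\big\|_2\le C(\eta)\,g(\ell).
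\end{equation}
Indeed, each such arc contains an out-arc of one of boundedly many annuli of size comparable to $\eta\ell$, and Corollary \ref{cor:conc} applies to each annulus. Below, rectangles have their sides parallel to the axes or to the diagonals.

\begin{lem}\label{lem:hard}
There is $\e>0$ with the following property. For every large regular $\ell$ there is a rectangle $R=\{|u|\le(1+3\e)w,\ |v|\le w\}$ with $c\ell\le w\le3\ell$, such that the expected number of pieces of $R$ joining its short sides is at least $c\,g(\ell)$.
\end{lem}

\begin{proof}
Rescale the out-arcs of $\Lambda_{2\ell}\setminus\Lambda_\ell$ by $\ell$, and divide their intensity by $g(\ell)$. This gives a probability measure on planar curves. By \eqref{eq:macro}, the expected number of disjoint subcurves of any given diameter is bounded. A bounded set of curves with such a bound on every scale is precompact for uniform convergence up to reparametrisation \cite{AB99}. So one compact set of nonconstant curves has mass at least $1/2$ for all large regular $\ell$.

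We claim that every nonconstant continuous curve $(x(t),y(t))$ has a subcurve whose bounding rectangle, in one of the two frames, is not a square. Suppose that $x$ and $y$ have the same oscillation on every interval. Take an interval $[t_0,t']$ inside which $x$ lies strictly between its values at the endpoints. The oscillation is smaller on each proper subinterval, so $y$ also has its extremes at the endpoints. After reflections and translations, $x$ and $y$ both have their minimum $0$ at $t_0$.

Fix $t\in[t_0,t']$. The running maxima of $x$ and $y$ agree. So they first attain their maximum over $[t_0,t]$ at the same time $t_1$, and $x(t_1)=y(t_1)$. Likewise they first attain their minimum over $[t_1,t]$ at a common time $t_2$, and so on. The times $t_n$ converge, so the oscillation on $[t_n,t]$, which equals $|x(t_{n+1})-x(t_n)|$, tends to zero. Hence $x(t)=y(t)$. The subcurve lies on a diagonal, and the claim follows.

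Thus each curve of the compact set crosses some non-square rectangle the long way, with room to spare. This is an open condition, so finitely many rectangles suffice. For each $\ell$, one of them is crossed with mass at least $c$. Translate it to the origin.
\end{proof}

\begin{lem}\label{lem:spike}
There is $\delta>0$ such that for all large regular $\ell$ and all $h$,
\[
\P^\infty(\varrho_h\le\ell/\delta)\le\delta\quad\Longrightarrow\quad\P^\infty(|\xi_h|\ge\delta\ell)\ge\delta .
\]
\end{lem}

\begin{proof}
\emph{Step 1.} Take $R$ from Lemma \ref{lem:hard}, and let
\[
R'=\{|u|\le(1+2\e)w,\ |v|\le(1+\e)w\},\qquad R''=\{|u|\le(1+3\e)w,\ |v|\le(1+\e)w\}.
\]
Use the sites of $X=\Lambda_r$ as pins. Let $n_s$ and $n_l$ be the expected numbers of pieces of $R'$ from $X$ to a given short side and to a given long side. Corners count as part of the short sides. We have $2n_s+2n_l\ge\E\nu_r$. We claim that $n_s$ is as large as we like, once $r$ and then $\ell$ are large.

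We may assume that $n_l$ is large. By Corollary \ref{cor:conc}, the following holds with probability at least $1/2$. At least $n_l/2$ pieces go from $X$ to each long side of $R'$, and at least $c\,g(\ell)$ pieces $b$ join the short sides of $R$ without visiting $\Lambda_{r+4}$. Here we used that $g(\ell)\to\infty$, while the number of wires in $\Lambda_{r+4}$ does not depend on $\ell$. Each such $b$ is disjoint from the pieces $a$ that start in $X$. By planarity, for one of the two long sides, $b$ shares a site with $\LE(a)$ for every $a$ going to that side.

Rewire these pairs. The first new arc goes from $X$ to the boundary of $R''$ and leaves $R'$ through a short side. The second is a piece of $R''$ of diameter at least $\e w/2$. By Lemma \ref{lem:surgery}, \eqref{eq:macro}, Corollary \ref{cor:conc} and Cauchy--Schwarz,
\[
c\,n_l\,g(\ell)\le C(n_s+1)\,g(\ell),
\]
with constants independent of $r$. This proves the claim. Fix $r$ so that, with probability at least $0.9$, there are pieces from $X$ to both short sides of $R'$.

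\emph{Step 2.} Rotate $R'$ by a right angle and translate it by a lattice vector $y$ with $\e w/4\le|y|\le\e w/2$. Let $\Omega$ be the bounding rectangle, in the frame $(u,v)$, of this copy and $R'$. For sites $x,x'$, let $a,b$ be the arcs from $x,x'$ to the first exit from $\Omega$, when they exist. We claim that there are $x,x'$ within bounded distance of $\{0,y\}$, with $|x-x'|\ge c\ell$, such that
\begin{equation}\label{eq:twoarcs}
\P\big(\text{$a$ and $b$ exist, and $a$ contains $x'$ or $(a,b)$ is in contact}\big)\ge c_0>0 .
\end{equation}

With probability at least $0.8$, two arcs from $X$ cross $R'$ to its short sides, and two arcs from $X+y$ do the same in the rotated copy. Together with $X$, the loop erasures of the first two form a connected set. So do the last two together with $X+y$, and these sets intersect. There are two cases.

In the first case, an arc from one box comes within distance $4$ of the other box. The set of sites whose trajectory visits a given box within one turn is almost surely finite. So if this case has probability at least $0.4$, then with probability at least $c$ the arc from a deterministic site of one box contains a deterministic site near the other box. This gives \eqref{eq:twoarcs}.

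In the second case, there are $x\in X$ and $x'\in X+y$ for which $a,b$ are disjoint and $\LE(a)$ shares with $b$ a site at distance more than $4$ from $x$, $x'$ and $\partial\Omega$. If this case has probability at least $0.4$, Lemma \ref{lem:surgery} gives \eqref{eq:twoarcs}.

\emph{Step 3.} Suppose that $\P^\infty(\varrho_h\le\ell/\delta)\le\delta$ with $\delta$ small, and put $t=|x-x'|/2$. The probability that a given site lies on a finite loop of diameter at least $c\ell$ tends to zero. So with probability at least $c_0/2$ the event in \eqref{eq:twoarcs} holds, $x,x'\in\cI$, and both $h$-segments leave $\Omega$.

If $a$ contains $x'$, the two segments end at the same pin, so one has displacement at least $t$. If $(a,b)$ is in contact and both displacements are less than $t$, the segments are disjoint. The swap then exchanges their last pins and makes $|\xi_h(x)|\ge t$. By Lemma \ref{lem:swap}, $3\,\P(|\xi_h|\ge t)\ge c_0/2$. Finite loops contribute $o(1)$ to this probability.
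\end{proof}

\begin{lem}\label{lem:first}
For some $\gamma>0$ there are $\gamma$-good pairs with arbitrarily small $h$.
\end{lem}

\begin{proof}
Let $M(h)$ be a median of $|\xi_h|$ under $\P^\infty$. Then $M(h)\to\infty$ as $h\to0$, and $M(h)\le C/h$. The Kolmogorov--Rogozin inequality \cite{Ess68} implies the following. If $n$ independent symmetric real variables each have modulus at least $t$ with probability at least $p$, their sum lies in a given interval of length $s\ge t$ with probability at most $Cs/(t\sqrt{np})$. Applied to Fourier exponentials, Lemma \ref{lem:indep} lets us compute $\E^\infty e^{-|\xi_{h/K}|^2/s^2}$, up to $o(1)$, as if the $h$-segments were independent. Hence for fixed $p$, fixed large $K$, small $h$ and large $t$,
\begin{equation}\label{eq:KR}
\P^\infty(|\xi_h|\ge t)\ge p\quad\Longrightarrow\quad M(h/K)\ge c\sqrt{Kp}\;t .
\end{equation}
Fix $K$ large in terms of $\delta$, and let $M_i=M(K^{-i})$. Then $M_{i+1}\ge K^{1/3}M_i$ for large $i$.

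Let $i$ be large and let $\ell\ge M_{i+2}$ be regular. By \eqref{eq:KR}, $\P^\infty(|\xi_{K^{-i-1}}|\ge\delta\ell)<\delta$. Lemma \ref{lem:spike} then gives $\P^\infty(\varrho_{K^{-i-1}}\le\ell/\delta)>\delta$. On this event all the constituent $K^{-i}$-segments have radius at most $2\ell/\delta$. If $\P^\infty(\varrho_{K^{-i}}>3\ell/\delta)$ were at least $1/4$, Lemma \ref{lem:indep} would bound the probability of the event by $3/K+o(1)<\delta$. Therefore
\[
\P^\infty\big(|\xi_{K^{-i}}|\ge M_i,\ \varrho_{K^{-i}}\le3\ell/\delta\big)\ge1/4 .
\]

It remains to keep $\ell/M_i$ bounded. Since $M_i\le CK^i$, at least half of the indices $i\le n$ satisfy $M_{i+2}\le K^5M_i$ when $n$ is large. For large such $i$ the intervals $[M_{i+2},K^{1/3}M_{i+2})$ are disjoint. Together they contain at least $\frac n8\log_2K$ of the first $n\log_2K+O(1)$ powers of two. As $1/8>1/11$, infinitely many of them contain a regular $\ell$.
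\end{proof}

\subsection{Diffusive behaviour}
In the next two lemmas $(h,L)$ is $\gamma$-good, $h$ is small, and constants may depend on $\gamma$. We write $\Delta=hL^2$. The \emph{tube} of a polygonal path $P\subset\R^2$ is the set of sites within Euclidean distance $10L$ of $LP$. An $h$-segment between two different pins \emph{follows} $P$ if it stays in the tube and its ends are within $10L$ of the corresponding ends of $LP$.

\begin{lem}\label{lem:tube}
We have $\Delta\to\infty$ as $h\to0$. Fix polygonal paths $P_1,\dots,P_n$, each beginning where the previous one ends. The expected number of pins from which $n$ successive segments follow $P_1,\dots,P_n$ is at least $c\Delta$. For $n=1$, this number is at least $c\Delta$ with probability at least $1-e^{-c\Delta}$. The constants depend on the paths.
\end{lem}

\begin{proof}
Goodness forces $L\to\infty$. By \eqref{eq:meanS}, the expected number of $x\in\mathcal E$ with $\varrho_{2h}(x)\le2L$ is at least $\gamma\E\nu_r-o(1)$. Their segments end at distinct $2h$-pins in $\Lambda_{3L}$. As $r$ is arbitrary, $\Delta\to\infty$.

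It suffices to argue along subsequences. Choose $z$ with $|z|\ge\gamma$ in the support of a limit of the law of $\xi_{2h}/L$ restricted to $\{\varrho_{2h}\le L\}$. The rotations of $z$ by right angles are in this support too. Approximate $P_1,\dots,P_n$ by a walk with these four steps. By Lemma \ref{lem:indep}, with probability at least $c$ the successive $2h$-segments from the origin have radius at most $2L$ and trace this walk, scaled by $L$, with total error at most $L$. With conditional probability at least $c$, the $h$-pins among their ends are exactly those at the ends of the $P_i$. Translate, and sum over starting pins within distance $L$ of the beginning of $LP_1$. The last assertion is Corollary \ref{cor:conc} applied to the tube.
\end{proof}

For $W\ge100L$, the \emph{ring} of size $W$ around $y$ consists of the tubes of the four straight paths of length $6W$ that are centred on, and contain, the sides of the square $y+[-\frac32W,\frac32W]^2$. A lattice path from $\Lambda_W(y)$ to the outside of $\Lambda_{2W}(y)$ crosses one of these tubes transversally, far from its ends. It therefore shares a site with every segment that follows this tube.

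\begin{lem}\label{lem:tail}
\textup{(i)} $k(L,400L)\le C\Delta$.

\textup{(ii)} $\E\varrho_h^q\le C_qL^q$ for every $q\ge1$.

\textup{(iii)} Let $B\subset B'\subset\Lambda_L$ be boxes centred at $0$, and condition on there being no pins in $B'$. Follow each trajectory that leaves $B$ until it returns to $B$ or meets a pin. Let $\cO$ be the set of pins reached and $\kappa=\E|\cO|$. Then
\[
\kappa\le C\Delta,\qquad\E\sum_{x\in\cO}|x|^q\le C_q(\kappa+1)L^q ,
\]
and for some constant $C_0$ the expected number of out-arcs of $\Lambda_{C_0L}\setminus B$ is at most $C(\kappa+1)$.
\end{lem}

\begin{proof}
Let $W=100L$. Call a site $y$ \emph{nice} if each tube of its ring of size $W$ is followed by at least $c\Delta$ segments, and $\Lambda_{4W}(y)$ contains at most $C\Delta$ pins. This event is determined inside $\Lambda_{4W}(y)$. By Lemma \ref{lem:tube} it fails with probability at most $e^{-c\Delta}$.

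(i) Let $N$ be the number of out-arcs of $\Lambda_{4W}\setminus\Lambda_L$, and suppose that $0$ is nice. At most $C\Delta$ of them contain a pin. Each of the others can be rewired with any of $c\Delta$ segments of the ring. If the segment runs from $p$ to $p'$, we get an arc from the inner boundary to $p'$ and an arc from $p$ to the outer boundary. Both stay in the annulus, so they are determined by $p,p'$. Lemma \ref{lem:surgery} gives $c\Delta\,\E[N-C\Delta;\,0\text{ nice}]\le C\Delta^2$. Since $\Var N\le3\E N$, this proves (i).

For (ii), the \emph{source arcs} consist of the single segment from $0$. For (iii), they are the arcs described there. Let $n(r)$ be the expected number of source arcs that leave $\Lambda_{rL}$. Let $n'(r)\le n(r)$ be the expected number that end at a pin outside $\Lambda_{rL}$. We claim that for a constant $r_0\ge400$,
\begin{equation}\label{eq:tailrec}
n(3r)\le\frac Cr\,n'(r)+e^{-c\Delta r}\,n(r),\qquad r\ge r_0 .
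\end{equation}

Take a grid of sites $y$ of mesh $\lfloor W\rfloor$ with $\Lambda_{5W}(y)\subset\Lambda_{3rL}\setminus\Lambda_{rL}$. Niceness is a finitely dependent percolation on this grid. By a Peierls bound, outside an event of probability $e^{-c\Delta r}$, every lattice path across the annulus visits $\Lambda_W(y)$ for at least $cr$ nice grid sites $y$. The exceptional event is independent of the number of source arcs that leave $\Lambda_{rL}$. It accounts for the last term of \eqref{eq:tailrec}.

Outside this event, let $a$ be a source arc stopped on leaving $\Lambda_{3rL}$. Then $\LE(a)$ shares a site with at least $cr\Delta$ segments in the rings of nice sites. These segments are disjoint from $a$, which has no pin in its interior. Rewire $a$ with one of them. The first new arc is a source arc ending at a pin outside $\Lambda_{rL}$. The second is determined by its first pin, and given the first arc there are at most $C\Delta$ choices for this pin. Lemma \ref{lem:surgery} gives \eqref{eq:tailrec}.

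In particular $n(3r)\le Cn(r)/r$, so $n(r)\le C_q\,r^{-q}\,n(3r_0)$ for $r\ge3r_0$. In case (ii) we have $n\le1$, and we are done. In case (iii), part (i) gives $n(r_0)\le C\Delta$. Counting the pins in $\Lambda_{r_0L}$ then gives $\kappa\le C\Delta$. Also \eqref{eq:tailrec} gives $n(3r_0)\le C\kappa+1$, and the moment bound follows. Finally, an out-arc of $\Lambda_{3r_0L}\setminus B$ either contains a pin of $\cO$ or is counted by $n(3r_0)$.
\end{proof}

Write $B_j=\Lambda_{\ell_j}$ and $k_{i,j}=k(\ell_i,\ell_j)$.

\begin{lem}\label{lem:all}
There is $\gamma_0>0$ such that $(h,\sigma(h))$ is $\gamma_0$-good for all small $h$. As $h\to0$, we have $D(h)\to\infty$ and $D(h/K)/D(h)\to1$, locally uniformly in $K\ge1$. Moreover
\begin{equation}\label{eq:initial}
\liminf_{i\to\infty}\,k_{i,i+n}/D_i\ge c/n\qquad\text{for every }n\ge1 .
\end{equation}
\end{lem}

\begin{proof}
Take a sequence of $\gamma$-good pairs with $h\to0$. For $K\ge1$ the pair $(h/K,L)$ is $\gamma/K$-good. So by Lemma \ref{lem:tail}(ii), $\varrho_{h/K}/L$ has bounded moments for bounded $K$. It follows that $\sigma(h)\asymp L$, and that finite cycles contribute $o(L^2)$ to $\sigma(h/K)^2$.

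By Lemma \ref{lem:indep}, every subsequential limit of $(Z_i/\sigma(h))_{i\ge1}$ is an i.i.d.\ sequence. Its moments are bounded in terms of $\gamma$. By lattice symmetry its displacements are centred, with covariance $\mathrm{Id}/(2m)$. Summing a geometric number of them gives $\sigma(h/K)^2\sim K\sigma(h)^2$, locally uniformly in $K$.

Now let $h\to0$ and then $K\to\infty$. By Donsker's theorem, $(\xi_{2h/K},\varrho_{2h/K})/\sigma(h/K)$ converges to the endpoint and radius of a Brownian motion stopped at an exponential time. The limit law depends only on $m$. So there is $\gamma_0$, independent of $\gamma$, with the following property. For some $K_0=K_0(\gamma)$, if $(h,L)$ is $\gamma$-good and $h$ is small, then $(h/K,\sigma(h/K))$ is $\gamma_0$-good for all $K\in[K_0,K_0^2]$. Apply this once to a pair from Lemma \ref{lem:first}, and then repeatedly with $\gamma=\gamma_0$. We reach all small $h$. The statements about $D$ follow from the previous paragraph and Lemma \ref{lem:tube}.

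Every small $h$ now has the form $h'/K$ with $h'$ good and $K$ as large as we like. Hence under $\P^\infty$ the successive $h$-pins after $0$, divided by $\sigma(h)$, converge to a planar Brownian motion observed at Poisson times. With probability at least $c/n$, this sequence avoids the disc of radius $3$ from its first step until it leaves the disc of radius $4^{n+1}$. Also $\ell_{i+1}/\ell_i\to2$. So for large $i$ we expect at least $cD_i/n$ $h_i$-pins in $B_i$ whose subsequent pins leave $B_{i+n}$ before returning to $B_i$. They give distinct out-arcs of $B_{i+n}\setminus B_i$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:main}(a)]
Take $h=h_j$ and $L=\ell_j$, so that $\Delta=D_j$. Let $P_1$ go from $(0,0)$ to $(200,0)$, let $P_2$ continue through $(200,100)$ to $(100,100)$, and let $P_3$ continue to $(100,-100)$. By Lemma \ref{lem:tube}, we expect at least $cD_j$ chains of pins $p_1,p_2,p_3,p_4$ whose segments follow these paths. This stays true if we require that the tubes contain at most $CD_j$ pins.

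The loop erasure of the first segment meets the third, far from the second. Rewire the first and third. We get segments from $p_1$ to $p_4$ and from $p_3$ to $p_2$. So $p_3$ now lies on a finite loop of diameter between $\ell_j$ and $C\ell_j$. The new pair is determined by $p_1$ and $p_3$, and there are at most $CD_j$ choices for $p_1$. By Lemma \ref{lem:surgery}, the expected number of pins in $\Lambda_{C\ell_j}$ on such loops is at least $c$. The pins are independent of the gates, so
\[
\P\big(\text{the loop through $0$ has diameter in }[\ell_j,C\ell_j]\big)\ge c/D_j .
\]
As $\ell_{j+1}/\ell_j\to2$, only boundedly many of these events can occur together.
\end{proof}

\subsection{Mixing in an annulus}

\begin{lem}\label{lem:mix}
Let $i$ be large and $j\ge i+20$. One can declare some ordered pairs of distinct out-arcs of $B_j\setminus B_i$ \emph{exchangeable}, so that the following holds.
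\begin{enumerate}
\item[(i)] Each exchangeable pair has a designated gate, passed by both arcs. After flipping it, the pair of out-arcs with the same inner ends is exchangeable and has the same designated gate.
\item[(ii)] The expected number of pairs that are not exchangeable is at most $CD_i^2e^{-c(j-i)}$.
\end{enumerate}
By time reversal, the same holds for in-arcs.
\end{lem}

\begin{proof}
Let $i_t=i+20t$. For $t\ge1$, \emph{stage $t$} of a trajectory leaving $B_i$ is its part between the first exits from $B_{i_t}$ and from $B_{i_{t+1}}$. It exists if the trajectory gets that far before returning to $B_i$. For each $t$ we will fix a deterministic order, and test whether the $t$-th stages of two arcs are in contact in this order. A pair of out-arcs is exchangeable if a test with $i_{t+1}\le j$ succeeds. Its designated gate is that of the swap at the first such $t$. This swap leaves earlier stages unchanged, so Lemma \ref{lem:swap} gives (i).

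Let $\cP_t$ be the set of pairs of out-arcs of $B_{i_t}\setminus B_i$ that fail all tests before $t$. By Lemma \ref{lem:tail}(i) and Corollary \ref{cor:conc}, $\E|\cP_1|\le CD_i^2$. Let $\cQ\subset\cP_t$ consist of the pairs whose $t$-th stages $a,b$ both exist and are not in contact in either order. We show that
\begin{equation}\label{eq:loss}
\E|\cP_t|\le C\,\E|\cP_t\setminus\cQ| .
\end{equation}
With the better of the two orders we then have $\E|\cP_{t+1}|\le(1-c)\E|\cP_t|$, which gives (ii).

Use $h=h_{i_t}$ and $L=\ell_{i_t}$, and take the rings of sizes $100L$ and $1000L$ around $0$. For each choice of one side of each ring, join the two straight paths into one simple polygonal path. Do this so that its tube does not overlap itself and lies in $\Lambda_{5000L}\setminus\Lambda_{50L}$. Let $E$ be the event that each of these $16$ tubes is followed by at least $c\Delta$ segments and contains at most $C\Delta$ pins. It has probability at least $1/2$ and is independent of $\cP_t$.

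Let $\cQ'\subset\cQ$ consist of the pairs for which some site of a tube is within distance $3$ of both $\LE(a)$ and $b$, or of both $\LE(b)$ and $a$. Lemma \ref{lem:surgery} with $d=3$ brings such stages into contact and leaves the earlier stages intact. So $\E|\cQ'|\le C\,\E|\cP_t\setminus\cQ|$.

Now suppose that $E$ holds, and take a pair in $\cQ\setminus\cQ'$. There is a tube $T$ such that every segment $e$ following $T$ visits sites of both $\LE(a)$ and $\LE(b)$ in $T'$. Here $T'$ is the part of $T$ at distance more than $20L$ from its beginning. Such a segment is disjoint from $a$ and $b$. Otherwise it would be contained in one of them, and the pair would be in $\cQ'$.

By symmetry, suppose that within $T'$ the segment $e$ reaches $\LE(b)$ first, at a site $z$. Stop $e$ at its first visit to a site of $\LE(a)$ in $T'$, and rewire $(b,e)$ at $z$. The arc $a$ stays at distance more than $3$ from $z$, so $a$ and the earlier stages are unchanged. The trajectory that began $b$ now visits a site of $\LE(a)$ in $T'$ before it leaves $B_{i_{t+1}}\setminus B_i$. So the modified pair lies in $(\cP_t\setminus\cQ)\cup\cQ'$.

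The first rewired arc ends at the first such visit, so it is determined by the modified pair and $T$. The second runs from a pin of $T$ to its first exit from $B_{i_{t+1}}$, which leaves at most $C\Delta$ choices. There were at least $c\Delta$ choices of $e$. Lemma \ref{lem:surgery} gives
\[
c\Delta\,\E\big[|\cQ\setminus\cQ'|;E\big]\le C\Delta\big(\E|\cP_t\setminus\cQ|+\E|\cQ'|\big).
\]
Together with $\E[|\cP_t|;E]\ge\frac12\E|\cP_t|$, these bounds prove \eqref{eq:loss}.
\end{proof}

We deduce that the resistances $1/k_{i,j}$ are almost subadditive.

\begin{lem}\label{lem:series}
Let $i_0<i_1<i_2<i_3$, with $i_0$ large and $i_2\ge i_1+20$. If $1/k_{i_0,i_2}+1/k_{i_1,i_3}\le\rho\le1$, then
\[
k_{i_0,i_3}\ge\frac{1-7\sqrt\rho}{\rho}-CD_{i_1}e^{-c(i_2-i_1)} .
\]
\end{lem}

\begin{proof}
Consider the pieces of the large annulus $B_{i_3}\setminus B_{i_0}$. Let $N$ of them cross it outwards, so that $N$ also cross it inwards. Call an out-arc or in-arc of the middle annulus $B_{i_2}\setminus B_{i_1}$ \emph{live} if it lies on one of these pieces. There are equally many live out-arcs and live in-arcs, say $M$. Let $X$ be the number of live out-arcs whose piece ends at the outer boundary. Let $Y$ be the number of live in-arcs whose piece ends at the inner boundary. On a piece that ends at the inner boundary each out-arc is followed by an in-arc, so $X+Y\ge M$.

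A \emph{tip} is the first middle out-arc of a piece that begins at the inner boundary. The number $N_1$ of tips is the number of out-arcs of $B_{i_2}\setminus B_{i_0}$. Exactly $N$ tips lie on pieces that end at the outer boundary. Pair one of the other $N_1-N$ tips with one of the $X$ arcs. They lie on different pieces. If the pair is exchangeable, the flip exchanges the endings of these pieces and preserves $M$. It produces one of the $N(M-X)$ pairs of the opposite kind.

Let $S$ be the number of non-exchangeable pairs of out-arcs or of in-arcs. The number of live ones of either kind is at most $\min(S,M^2)\le M\sqrt S$. Dividing by $M$, with $0/0=0$, we obtain
\[
\E\frac{(N_1-N)X}{M}\le\E\frac{N(M-X)}{M}+\E\sqrt S,\qquad\text{that is,}\qquad\E\frac{N_1X}{M}\le k_{i_0,i_3}+\E\sqrt S .
\]
Since $X/M\le1$ and $\Var N_1\le3k_{i_0,i_2}$,
\[
\E\frac XM\le\frac{k_{i_0,i_3}+\E\sqrt S}{k_{i_0,i_2}}+\sqrt{3\rho}\,.
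\]
The same argument for in-arcs bounds $\E[Y/M]$, with $k_{i_1,i_3}$ in the denominator. The two left sides sum to at least $\P(N_1>0)\ge1-3\rho$. Lemma \ref{lem:mix}(ii) bounds $\E\sqrt S$.
\end{proof}

\begin{cor}\label{cor:series}
Fix $A$ and let $j\to\infty$. If $i<i'$ are within $A\log D_j$ of $j$, then $k_{i,i'}\ge D_j^{1-o(1)}$. If moreover $D_t/D_j\in[\frac12,2]$ for all $|t-j|\le4A\log D_j$, then $k_{i,i'}\ge c_AD_j/\log D_j$.
\end{cor}

\begin{proof}
By Lemma \ref{lem:all}, $D_{t+1}/D_t\to1$. So $\log D_j=o(j)$, and $D_t=D_j^{1+o(1)}$ throughout the window $|t-j|\le4A\log D_j$. Let $R(n)$ be the maximum, over the intervals $[i,i+n]$ in this window, of $\min_{i\le t\le i+n}D_t/k_{i,i+n}$. Cover an interval of length $2n-w$ by two of length $n$. Lemma \ref{lem:series} gives
\begin{equation}\label{eq:Rrec}
R(2n-w)\le2R(n)\Big(1-\sqrt{R(n)}\,D_j^{-1/3}-CR(n)\,\Theta\,e^{-cw}\Big)^{-1},
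\end{equation}
provided that the bracket is positive. Here $\Theta$ is the largest ratio of two values of $D_t$ on such an interval, so $\Theta\le e^{o(1)n}$.

By \eqref{eq:initial}, we can fix a large $n_0$ such that $R(n_0)\le n_0^2$ for large $j$. Iterate \eqref{eq:Rrec} from $n_0$ with $w=\lfloor n/2\rfloor$. While $R(n)\le n^2$, the bracket is at least $0.9$. Since $2/0.9<(3/2)^2$, the bound $R(n)\le n^2$ persists. The interval $[i,i']$ lies in an interval of the window whose length is one of the values reached. Monotonicity of $k$ gives the first claim.

Under the extra hypothesis $\Theta\le4$. Iterate instead with $n_{s+1}=2n_s-\lfloor\sqrt{n_s}\rfloor$. Again $R(n_s)\le n_s^2$ persists. The errors $n_sD_j^{-1/3}+Cn_s^2e^{-c\sqrt{n_s}}$ now have a small sum, so $R(n_s)\le C2^s$. As $n_s\ge c2^s$, the second claim follows.
\end{proof}

\subsection{The growth of the diffusivity}
Let $F=\xi_h$ be the first $h$-pin after $0$ on its cycle, and let $G$ be the last one before $0$. Both are $0$ if the cycle has no pin other than possibly $0$. Put $v_n=\E[|\pi^n(0)|^2;|\mathcal C(0)|>n]$, so that $v_n\le Cn^2$. Summing over the positions of the pins along the cycle gives
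\[
D(h)=h^2\sum_{n\ge1}(1-h)^{n-1}v_n,\qquad\E|F-G|^2=h^2\sum_{n\ge2}(n-1)(1-h)^{n-2}v_n .
\]
Therefore
\begin{equation}\label{eq:derivative}
D'(h)=2\sigma(h)^2-\E|F-G|^2=2\,\E[F\cdot G].
\end{equation}

\begin{lem}\label{lem:flow}
There are constants $A,s$ such that for all large $j$, with $n=\lceil A\log D_j\rceil$,
\[
|D_{j+1}-D_j|\le C+\frac{CD_j}{k_{j-2n,\,j+s}} .
\]
\end{lem}

\begin{proof}
Let $h\in[h_{j+1},h_j]$ and $L=\sigma(h)$, so that $hL^2\sim D_j$. Put $B=B_{j-2n}$ and $B'=B_{j-n}$. For large $A$, the probability of a pin in $B'$ is at most $D_j^{-10}$. By Lemma \ref{lem:mix}, so is the expected number of non-exchangeable pairs in $B'\setminus B$. From now on we condition on there being no pin in $B'$. By Lemma \ref{lem:tail}(ii), this changes $\E[F\cdot G]$ by $O(L^2D_j^{-5})$.

Let $\cO$ and $\kappa$ be as in Lemma \ref{lem:tail}(iii), and define $\cO^-$ in the same way for the reversed trajectories. Each segment between pins that visits $B$ contributes one pin to each set, so $|\cO^-|=|\cO|$. Unless $F=G=0$, we have $F\in\cO$ and $G\in\cO^-$. Choose $s$ with $\ell_{j+s}\ge C_0L$. Since $k_{j-2n,j+s}\to\infty$ by Corollary \ref{cor:series}, Lemma \ref{lem:tail}(iii) gives $\kappa\ge c\,k_{j-2n,j+s}$.

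Let $\mathcal G$ be generated by the following data:
\begin{itemize}
\item the pins and the positions of all gates;
\item the states of the gates that do not have both endpoints in $B'\setminus B$;
\item the pairs of ends of those pieces of $B'\setminus B$ that do not cross it.
\end{itemize}
Then $\mathcal G$ determines $\cO$, $\cO^-$ and the sets of ends of the crossing pieces. Let $\tau^+$ and $\tau^-$ be the bijections from inner ends to outer ends given by the out-arcs and the in-arcs. The variables $F,G$ are functions of $\mathcal G$, $\tau^+$ and $\tau^-$.

The flips of Lemma \ref{lem:mix} preserve the data generating $\mathcal G$. So given $\mathcal G$, composing $\tau^+$ or $\tau^-$ with a transposition of two inner ends changes the law of $(\tau^+,\tau^-)$, in total variation, by at most the probability that this pair is not exchangeable. Every permutation is a product of distinct transpositions. By the triangle inequality and averaging, we can couple $\tau^\pm$ with conditionally independent uniform bijections, with failure probability at most $CD_j^{-10}$. Let $\tilde F,\tilde G$ be computed from the uniform bijections. They too lie in $\cO\cup\{0\}$ and $\cO^-\cup\{0\}$. Lemma \ref{lem:tail}(iii) with $q=4$ and Cauchy--Schwarz give
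\[
\big|\E[F\cdot G]-\E[\tilde F\cdot\tilde G]\big|\le CL^2D_j^{-4}.
\]

Permute the outer ends of out-arcs that lead to the pins of $\cO$. This preserves the uniform law and permutes the value of $\tilde F$ accordingly. It does not change $\tilde G$, because the backward trajectory from $0$ uses none of these ends before it meets a pin. The same holds with the roles reversed. So, given $\mathcal G$ and the event $\tilde F\ne0$, the variables $\tilde F,\tilde G$ are independent and uniform on $\cO,\cO^-$. With $S^+=\sum_{x\in\cO}x$ and $S^-=\sum_{x\in\cO^-}x$,
\[
\big|\E[\tilde F\cdot\tilde G]\big|\le\E\Big[\frac{|S^+|\,|S^-|}{|\cO|^2};\,\cO\neq\emptyset\Big].
\]

Apply Corollary \ref{cor:conc} to the pieces of $\Lambda_r\setminus B$ from the inner boundary to a pin, and let $r\to\infty$. For each $r$ the sum of their last pins has mean zero by symmetry. We get
\[
\E|S^+|^2\le3\,\E\sum_{x\in\cO}|x|^2\le C\kappa L^2,\qquad\P(|\cO|<\kappa/2)\le e^{-\kappa/20},
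\]
and by time reversal the same bound for $S^-$. The event $\{|\cO|\ge\kappa/2\}$ therefore contributes at most $CL^2/\kappa$. By the fourth moment bound, its complement contributes at most $CL^2\sqrt\kappa\,e^{-\kappa/40}$.

Altogether $|\E[F\cdot G]|\le CL^2(1/\kappa+1/D_j)$. By \eqref{eq:derivative}, $|hD'(h)|\le C+CD_j/k_{j-2n,j+s}$. Integrate over $[h_{j+1},h_j]$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:main}(b)]
Lemma \ref{lem:flow} and the first part of Corollary \ref{cor:series} give $|D_{j+1}-D_j|\le D_j^{1/2}$ for all large $j$. Hence for any fixed $A'$ we have $D_t/D_j\to1$ uniformly in $|t-j|\le A'\log D_j$. The second part of Corollary \ref{cor:series} now gives $k_{j-2n,j+s}\ge cD_j/\log D_j$. Using Lemma \ref{lem:flow} again, we get $|D_{j+1}-D_j|\le C\log D_j$. This proves Proposition \ref{pro:main}, and with it Theorem \ref{thm:main}.
\end{proof}

\section{Generalisations}\label{sec:gen}

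\subsection{Other graphs}
Lemma \ref{lem:network} and Corollary \ref{cor:conc} use no geometry. The proofs of Lemmas \ref{lem:many} and \ref{lem:indep} work on $\Z^d$ for every $d$. So in any dimension and at any $\beta$, the number of infinite cycles is almost surely $0$ or $\infty$, and infinite cycles have asymptotically independent increments. Planarity first enters in Lemma \ref{lem:spike}.

\subsection{The rate of decay}
The proof is by contradiction and gives no rate for $\P(|\mathcal C(0)|>n)$. The analogy with two-dimensional localisation suggests that the diameter of a cycle has an exponential tail, on a length scale exponential in $\beta$. We do not prove this.

\subsection{Double bars and loop weights}
The theorem concerns crosses only. With double bars a trajectory can reverse its direction in time, so the constructions in Lemmas \ref{lem:surgery} and \ref{lem:many} would have to be redone. For a loop weight $\theta\ne1$ the gates are no longer independent, and the proof of Lemma \ref{lem:network} does not apply. We leave both extensions open.

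\end{document}
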